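\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}\newcommand\RR{\mathbb R}\newcommand\TT{\mathbb T}
\newcommand\cA{\mathcal A}\newcommand\cE{\mathcal E}\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}\newcommand\cK{\mathcal K}\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}\newcommand\cS{\mathcal S}\newcommand\cT{\mathcal T}
\newcommand\cX{\mathcal X}\newcommand\cY{\mathcal Y}\newcommand\bK{\mathbf K}
\newcommand\ga{\mathfrak a}\newcommand\gb{\mathfrak b}\newcommand\gk{\mathfrak k}
\newcommand\gm{\mathfrak m}\newcommand\gn{\mathfrak n}\newcommand\gs{\mathfrak s}
\newcommand\gt{\mathfrak t}\newcommand\gu{\mathfrak u}
\newcommand\hg{\widehat{\mathfrak g}}\newcommand\ha{\widehat{\mathfrak a}}
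\newcommand\hW{\widehat W}\newcommand\hv{h^\vee}
\newcommand\la{\langle}\newcommand\ra{\rangle}
\newcommand\p{\partial}\newcommand\bp{\bar\partial}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{The spherical Hecke algebra of a complex loop group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define the convolution of Cartan double cosets in a complex loop group, solving a problem left open by Braverman and Kazhdan. The construction works at every real level above the critical one. We compute the structure constants and the spherical functions, and prove a Satake isomorphism. The main tool is the fact that the Bruhat cells of the compact loop group are minimal submanifolds for the $L^2$-metric, with factorially small volumes.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

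\subsection{Complex groups}
Let $G$ be a simple, simply connected complex group of rank $r$, with maximal compact subgroup $K=\{g: g^*=g^{-1}\}$ and $*$-stable maximal torus $\TT=\TT_K\exp\ga$. We normalize the invariant form so that long roots have square $2$, and use it to identify $\ga$ with its dual. Write $W$, $Q^\vee$, $P^+$, $\bar\rho$, $\hv$ for the Weyl group, the coroot lattice, the dominant weights, the half-sum of positive roots and the dual Coxeter number.

Spherical analysis on $G$ rests on two facts. First, $K\backslash G/K$ is the dominant chamber. Second, double cosets can be multiplied, by averaging $f(gkg')$ over $k\in K$. This gives a commutative algebra whose characters are Harish-Chandra's spherical functions. Braverman and Kazhdan \cite{BK2} proved the first fact for holomorphic loop groups. They left open the construction of the algebra, whose $p$-adic counterpart they had built in \cite{BK1}. That construction is the subject of this paper.

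The answer involves the following functions. Let $\cA\subset\ga$ be the closed fundamental alcove, identified with the conjugacy classes of $K$ by $y\mapsto\exp(2\pi iy)$. Let $dy$ be the image of the Haar probability measure, and let $\chi_\lambda$, $\lambda\in P^+$, be the characters. For $T>0$ put
$$
b_T(\lambda)=\frac{(2\pi/T)^{r/2}}{\vol(\ga/Q^\vee)}\,e^{-2\pi^2|\lambda+\bar\rho|^2/T},\qquad
\Theta_T(u,y)=\sum_{\lambda\in P^+}b_T(\lambda)\chi_\lambda(u)\overline{\chi_\lambda(y)} .
$$
Let $\hW=W\ltimes Q^\vee$ and $\Pi(u)=\prod_{\alpha>0}2\sin\pi(\alpha,u)$. Poisson summation gives
\begin{equation}\label{poisson}
\vartheta_T(u,y):=\sum_{w\in\hW}(-1)^{\ell(w)}e^{-T|u-wy|^2/2}=\Pi(u)\Pi(y)\Theta_T(u,y).
\end{equation}

\subsection{The loop group and its double cosets}
Let $\hg=\mathfrak g[z,z^{-1}]\oplus\CC c\oplus\CC d$ be the affine algebra, with simple roots $\alpha_0,\dots,\alpha_r$. We identify $\ha=\ga\oplus\RR c\oplus\RR d$ with its dual, so that the null root is $c$. For $y\in\ga$ set
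$$
[y]=y+d-\tfrac12|y|^2c,\qquad\text{so that}\quad ([u],[y])=-\tfrac12|u-y|^2,\quad w[y]=[wy].
$$
As Weyl vector we take $\rho=\hv[u_0]$, where $u_0=\bar\rho/\hv$. Note that $(\rho,\rho)=0$. Choose fundamental weights $\Lambda_i$ with sum $\rho$, and unit highest vectors $v_i\in L(\Lambda_i)$, $v\in L(\rho)$.

Let $\cL$ be the basic central extension by $\CC^*$ of the group of real analytic loops in $G$, and let $\cK\subset\cL$ be its unitary form. For $t>0$ put $\cG_t=\cL e^{td/2}\cL$. We regard its elements as bounded operators on the completions of the $L(\Lambda_i)$. Write $a_x=e^{x/2}$ for $x\in\ha$, and $a_{y,t}=a_{t[y]}$. The Cartan decomposition says that, up to central factors, the $a_{y,t}$ with $y\in\cA$ represent $\cK\backslash\cG_t/\cK$. This is the theorem of \cite{BK2} for loops holomorphic on $\CC^*$; for analytic loops see Lemma \ref{cartan}.

A function has \emph{level} $l\in\RR$ if $f(\zeta g)=|\zeta|^{2l}f(g)$ for $\zeta$ in the central $\CC^*$. Thus bi-invariant functions of level $l$ on $\cG_t$ are the same as class functions on $K$. We fix
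$$
l>-\hv,\qquad \kappa=l+\hv>0,\qquad s=l/\hv>-1.
$$
Let $\cH_{l,t}$ be the dual of the space of smooth functions of this kind, and put $\cH_l=\bigoplus_{t>0}\cH_{l,t}$. Every double coset defines an element of $\cH_l$.

\subsection{Integration over the compact form}
Let $N^\pm\subset G$ be the opposite maximal unipotent subgroups. Let $\cN^+$ be the group of holomorphic maps $\{|z|<1\}\to G$ sending $0$ into $N^+$, with the topology of locally uniform convergence. Define $\cN^-$ in the same way using $\{|z|>1\}\cup\{\infty\}$ and $N^-$. Let $\cY$ be the space of formal products $k=n_-hn_+$, where $n_\pm\in\cN^\pm$ and $h\in\TT\times\CC^*$. Put $\sigma(k)=\la kv,v\ra$. The function $|\sigma|^{2s}$ has level $l$.

Let $\bK$ be the group of polynomial loops in $K$, with its bi-invariant $L^2$-metric. It is the union of the finite-dimensional Bruhat cells $\bK_w$, $w\in\hW$. Let $\vol_w$ be the Riemannian volume of $\bK_w$. For $\beta>0$ put
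$$
\vol^\beta=\sum_{w\in\hW}\beta^{\ell(w)}\vol_w,\qquad
Z_\beta=\int|\sigma|^{2s}d\vol^\beta,\qquad m_\beta=Z_\beta^{-1}|\sigma|^{2s}\vol^\beta .
$$
We shall see that $Z_\beta<\infty$. By Birkhoff factorization, $m_\beta$ is a probability measure on $\cY/\CC^*$.

\begin{Thm}\label{haar}
Every sequence $\beta\to\infty$ has a subsequence along which $m_\beta$ converges weakly to a probability measure $m$ on $\cY/\CC^*$. For any such $m$, the integral
$$
\int f(k)\,dk:=\int f\,|\sigma|^{-2s}\,dm
$$
of functions of level $l$ is invariant under left and right translations by $\cK$.
\end{Thm}

\subsection{The Satake isomorphism}
Fix such an $m$. The points of $\cY$ are not loops, but for $g\in\cG_t$, $g'\in\cG_{t'}$ and almost every $k$, the product $gkg'$ belongs to $\cG_{t+t'}$. We can therefore define convolution as in finite dimensions:
\begin{equation}\label{conv}
\la\phi*\phi',f\ra=\Big\la\phi\otimes\phi',\ (g,g')\mapsto\int f(gkg')\,dk\Big\ra .
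\end{equation}
Define the Iwasawa projection $H(gk)\in\ha$ by $(\Lambda_i,H)=\log\|gkv_i\|^2$ and $(c,H)=t$. For $u\in\ga_\CC$, define the spherical function and the Satake transform by
$$
\Phi_u(g)=\int e^{(\kappa[u]-\rho,\,H(gk))}\,dk,\qquad \cS(\phi)(u)=\la\phi,\Phi_u\ra .
$$
Finally, let $\cT_t$ be the space of entire $\hW$-invariant functions $F$ on $\ga_\CC$ such that, for some $C$ and $N$,
$$
|(\Pi F)(u+iu')|\le C(1+|u'|)^Ne^{\kappa t|u'|^2/2}\qquad(u,u'\in\ga).
$$

\begin{Thm}\label{main}
Let $l>-\hv$.
\begin{enumerate}
\item Let $t=t_1+t_2$, and let $f$ be a continuous bi-invariant function of level $l$ on $\cG_t$. Then
$$
\int f(a_{y_1,t_1}k\,a_{y_2,t_2})\,dk=\int_\cA f(a_{y,t})\,
\frac{\Theta_{\hv t}(u_0,y)\ j(y_1,y_2,y)}{\Theta_{\hv t_1}(u_0,y_1)\,\Theta_{\hv t_2}(u_0,y_2)}\,dy,
$$
where, with $N^\lambda_{\lambda_1\lambda_2}$ the tensor product multiplicities of $G$,
$$
j=\sum_{\lambda_1,\lambda_2,\lambda}N^\lambda_{\lambda_1\lambda_2}\,
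\frac{b_{\kappa t_1}(\lambda_1)\,b_{\kappa t_2}(\lambda_2)}{b_{\kappa t}(\lambda)}\,
\overline{\chi_{\lambda_1}(y_1)\chi_{\lambda_2}(y_2)}\,\chi_\lambda(y).
$$
This kernel is real analytic on $K^3$. In particular \eqref{conv} is well defined and does not depend on $m$.
\item The integral $\Phi_u$ converges for all $u$, and
$$\Phi_u(a_{y,t})=\Theta_{\kappa t}(u,y)\big/\Theta_{\hv t}(u_0,y).$$
\item The algebra $\cH_l$ is associative and commutative, and
$$\cS:\cH_l\longrightarrow\bigoplus_{t>0}\cT_t$$
is an isomorphism of graded algebras.
\item If $l\le0$, then for $a=a_{y_1,t_1}$, $a'=a_{y_2,t_2}$ and $f$ as in (1),
$$
\int f(aka')\,dk=\lim_{\beta\to\infty}\frac1{Z_\beta}\sum_{w\in\hW}\beta^{\ell(w)}\int_{\bK_w}f(aka')\,d\vol_w(k).
$$
\end{enumerate}
\end{Thm}

\subsection{Remarks}\ \par
1) The range of levels is optimal in the following sense. For $l\le-\hv$, the integrals defining the spherical functions diverge identically, whichever non-zero invariant measure on $\cY$ is used; see Section \ref{periodic}.

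2) The case $l=0$ concerns the group of \cite{BK2} itself, with no central extension. Then the product of two double cosets is a probability measure, and (4) is an equidistribution theorem whose statement involves only polynomial loops $k$.

3) If $\Lambda=\kappa[u]-\rho$ is dominant integral, then (2) and the Weyl--Kac formula give $\Phi_u(g)=\Pi(u_0)\Pi(u)^{-1}\operatorname{tr}(g^*g\,|\,L(\Lambda))$. So (2) is the affine form of Harish-Chandra's formula for complex groups. For the $p$-adic theory see \cite{BK1}, \cite{GR}, \cite{BKP}.

4) Invariant measures on completed loop groups were introduced by Pickrell \cite{Pi1}, \cite{Pi2}. He obtained one at level $0$ as a limit of Wiener measures, and formulated conjectures at other levels. Baverez \cite{Ba} constructed and characterized a one-sided version for $l>0$. Our construction is different and covers all $l>-\hv$, but the use of root $SU(2)$'s to prevent escape of mass is Pickrell's idea. The function $\mathbf c(u)$ that we compute along the way is the one predicted by his diagonal distribution conjecture. We do not address the uniqueness of $m$.

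5) The sums $\vartheta_T$ appear as integrals over affine coadjoint orbits in the work of Frenkel \cite{Fr}; see also \cite{De}. The fact that the radial part of the affine Casimir element is a heat operator goes back, in the setting of conjugation invariant functions, to \cite{EFK}.

\subsection{Organization of the paper}
Section \ref{S:pre} collects facts about loop groups. Section \ref{S:fd} contains the estimates on individual Bruhat cells, and Section \ref{S:haar} deduces Theorem \ref{haar} from them. We compute $\Phi_u$ in Section \ref{S:sph} and finish the proof of Theorem \ref{main} in Section \ref{S:proof}.

\section{Preliminaries on loop groups}\label{S:pre}

\subsection{Notation}
Let $\gb\supset\gn$ be the Iwahori subalgebra of $\mathfrak g[z,z^{-1}]$ and its radical. Let $e_\alpha$ be an orthonormal basis of $\gn$ consisting of root vectors. From now on $\alpha$ runs over the positive affine roots, counted with multiplicity. Put $f_\alpha=e_\alpha^*$, so that $[e_\alpha,f_\alpha]=\alpha$. The Chevalley generators are $e_i,f_i$, and $K_i\cong SU(2)$ are the corresponding subgroups.

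Let $D$ be the operator $-\rho$ on $L(\rho)$. It is non-negative, with kernel $\CC v$. A weight $\nu$ of depth $n$ has $\ga$-component $O(1+\sqrt n)$. Hence for each $t_0>0$ there are $\tau>0$ and $C$ such that
\begin{equation}\label{depth}
(\rho-\nu,t[y])\ge2\tau(\rho-\nu,\rho)-C\qquad(t\ge t_0,\ y\in\cA)
\end{equation}
for all weights $\nu$ of $L(\rho)$.

\subsection{Analytic vectors}\label{analytic}
Let $\cL_\epsilon\subset\cL$ be the Banach--Lie group lying over the loops with $\sum e^{\epsilon|n|}\|\gamma_n\|<\infty$. We use three standard facts; see \cite{GW} and \cite[Ch.~3, 8, 9]{PS}.
\begin{itemize}
\item[(i)] The action of $\hg$ on $L(\Lambda)$ integrates to $\cL$, and $\cK$ acts unitarily. For $-\epsilon<\tau'<\tau<\epsilon$, the operator $e^{-\tau'd}\gamma e^{\tau d}$ is bounded and norm continuous in $\gamma\in\cL_\epsilon$.
\item[(ii)] (Iwasawa decomposition.) $\cL=\cK\exp(\ga+\RR c)\,(\cN^+\cap\cL)$.
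\item[(iii)] The $K_i$ generate the preimage of $\bK$ in $\cK$. Each element of $\cK$ is a limit of elements of this subgroup in some $\cL_\epsilon$.
\end{itemize}
The estimate in (i) comes from the energy bound
$$\|Xz^n\xi\|\le C(1+|n|)^{1/2}\|X\|\,\|(1+|d|)^{1/2}\xi\|.$$
It gives $\|e^{-\tau'd}X^je^{\tau d}\|\le(C\|X\|\sqrt j)^j$ for $X$ in the Lie algebra of $\cL_\epsilon$, so the exponential series converges.

Let $E$ be the separable Fr\'echet space of collections of formal matrices $k$ on the $L(\Lambda_i)$ such that $e^{\tau d}ke^{\tau d}$ is bounded for all $\tau>0$. By (i), $\cL$ acts continuously on $E$ from both sides. Translations of $k\in\cY$ are understood in $E$. If $(c,x)>0$ and $(c,x')>0$, then
\begin{equation}\label{prod}
a_x\,k\,a_{x'}=(a_xn_-a_x^{-1})\cdot a_xha_{x'}\cdot(a_{x'}^{-1}n_+a_{x'}),
\end{equation}
and the outer factors are analytic loops. So $\cY$ embeds continuously in $E$, and $a_xka_{x'}\in\cG_{(c,x+x')}$.

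\begin{Lem}\label{cartan}
Every $g\in\cG_t$ lies in $\cK a_x\cK$ for a unique $x=t[y]+\theta c$ with $y\in\cA$ and $\theta\in\RR$. The element $x$ depends continuously on $g$ in the operator norm.
\end{Lem}

\begin{proof}
Uniqueness and continuity hold because $e^{(\Lambda_i,x)/2}$ is the norm of $g$ on $L(\Lambda_i)$.

Let $g=\gamma_1e^{td/2}\gamma_2$ and $q=e^{t/2}$. Embed $G$ in some $GL(V)$, compatibly with $*$, as the stabilizer of a tensor. By Donaldson's theorem \cite[Theorem 1]{Do}, a holomorphic bundle on a compact bordered Riemann surface has a unique flat Hermitian metric with prescribed smooth boundary values. Apply it on $1\le|z|\le q$, with boundary values $(\gamma_2\gamma_2^*)^{-1}(z)$ on the inner circle and $(\gamma_1^*\gamma_1)(z/q)$ on the outer one.

By uniqueness, the solution is compatible with tensor operations and orthogonal sums. So the defining tensor is parallel, and the metric is $U^*U$ with $U$ multivalued, holomorphic and $G$-valued, with monodromy in $K$. After multiplying $U$ by a constant in $K$ we have $U=z^y\psi(z)$, with $y\in\cA$ and $\psi$ single valued. The loops $k_2=\psi\gamma_2$ and $k_1=\gamma_1\psi(qz)^{-1}q^{-y}$ are unitary. They are analytic, because $\psi$ extends across the boundary by reflection. Up to a central factor, $\psi(qz)e^{td/2}=e^{td/2}\psi(z)$. Hence $g=k_1e^{t(y+d)/2}k_2$ up to a central factor.
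\end{proof}

\subsection{The Casimir identity}\label{casimir}
For $X\in\hg$ let $\p_X$ and $\bp_X$ be the derivatives in $\zeta$ and $\bar\zeta$ at $0$ along $g\mapsto e^{\zeta X}g$. For a polynomial loop $X$, the operator
$$\cX_X=\p_X-\bp_{X^*}$$
is a complex combination of infinitesimal left translations by $\cK$.

Let $g=a_xk$ with $(c,x)>0$ and $k\in\cY$. By (ii) we can write
\begin{equation}\label{iwasawa}
g=\gamma\,a_{H(g)}\,n,\qquad\gamma\in\cK,\quad n\in\cN^+ .
\end{equation}
For $\mu\in\ha$ we have
\begin{align*}
J_\mu(X)&:=\p_X(\mu,H)=(\Ad(\gamma)\mu,X),\\
Q_\mu(X)&:=\bp_X\p_X(\mu,H)=\sum_\alpha(\mu,\alpha)\,|(\Ad(\gamma^{-1})X,e_\alpha)|^2 .
\end{align*}
We omit the subscript when $\mu=\rho$. With $\eta=\gamma v$, this means $J(X)=\la X\eta,\eta\ra$ and $Q(X)=\|X\eta\|^2-|J(X)|^2$.

Define the \emph{energy} $\cE=\la D\eta,\eta\ra=-J(\rho)$. Since $(\rho,\rho)=0$, the number $2\cE$ is the square of $\Ad(\gamma)\rho-\rho$. This is the squared $L^2$-norm of the loop $\Ad(\gamma)\bar\rho-\bar\rho-\hv z\gamma'\gamma^{-1}$. Thus $\|\gamma'\|_{L^2}\le C(1+\sqrt\cE)$. Also $Q(X)\le C\|X\|_{L^2}\|\Ad(\gamma^{-1})X\|_{H^1}$ by the Cauchy--Schwarz inequality. Therefore
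\begin{equation}\label{Qbound}
Q(Xz^n)\le C\|X\|^2\,(1+|n|+\sqrt\cE)\qquad(X\in\mathfrak g).
\end{equation}

Put $F=e^{(\mu,H)}$, and let $\square$ be the Laplacian of $\ha$, formed with the operators $\p_X$. Then
\begin{gather}
2\sum_\alpha\bp_{e_\alpha}\p_{e_\alpha}F+\square F+2\p_\rho F=(\mu,\mu+2\rho)F,\label{cas}\\
\bp_{f_\alpha}\p_{f_\alpha}F=\bp_{e_\alpha}\p_{e_\alpha}F+\p_\alpha F.\label{comm}
\end{gather}
Indeed, for dominant integral $\mu$ we have $F=\|gv_\mu\|^2$, and these are the Casimir identity and the relation $[e_\alpha,f_\alpha]=\alpha$. After division by $F$, all terms are polynomial in $\mu$. The part of \eqref{cas} linear in $\mu$, evaluated at $\rho$, reads
\begin{equation}\label{linear}
\sum_\alpha Q(e_\alpha)=\cE-\tfrac12\sum_jQ(x_j),
\end{equation}
where $x_j$ is an orthonormal basis of $\ga$.

These formulas show that the following quantities are $O((1+\cE)F)$: the first and second derivatives of $F$ along fixed polynomial loops, the derivative $\p_dF$, and $\sum_\alpha|\bp_{e_\alpha}\p_{e_\alpha}F|$.

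Finally, if $\xi$ is in the orbit of the highest line of $L(\rho)$, the split Casimir element acts on $\xi\otimes\xi$ by $(\rho,\rho)=0$. Pairing the first factor with $v$ gives
\begin{equation}\label{kostant}
\sum_\alpha\la e_\alpha\xi,v\ra f_\alpha\xi=\la\xi,v\ra D\xi .
\end{equation}

\section{Some finite-dimensional statements}\label{S:fd}

In this section we work on one cell $\bK_w$ at a time. It is a principal $\TT_K$-bundle over the Schubert cell, whose complex dimension is $\ell=\ell(w)$. It is semialgebraic, and its boundary has real codimension at least $2$. Its closure contains $1$, so $\sigma\ne0$ almost everywhere. The functions we integrate do not depend on the lift of $k$ to $\cK$. Integrals are taken against $\vol_w$, and constants do not depend on $w$.

\subsection{Tangent spaces}
Write tangent vectors at $k\in\bK_w$ as $Xk$, where $X$ lies in the Lie algebra $\gk$ of $\bK$. Let $\gt$ be the Lie algebra of $\TT_K$. Put
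$$
\gs=\gb+\Ad(k)\gb,\qquad\gu=\gn\cap\Ad(k)\gn .
$$
Then $\gu$ is the annihilator of $\gs$. Let $P=P(k)$ be the orthogonal projection of $\gn$ onto $\gu$, and let $\gm=\ker P$. We have $\gs=\gb\oplus\gm^*$. The tangent space is
$$\gk\cap\gs=\gt\oplus\{Y-Y^*:Y\in\gm\},$$
and the normal space is $\{Y-Y^*:Y\in\gu\}$. So for $Y\in\gn$, the normal component of $\cX_Y$ is $\cX_{PY}$.

The space $\gu$ is conjugate under the Iwahori subgroup to a sum of root spaces. Hence the inclusion $\Ad(k^{-1})\gu\subset\gn$ holds in $\hg$ too, with no central term. In particular $\gu$ kills $kv$.

\begin{Lem}\label{minimal}
The cell $\bK_w$ is a minimal submanifold of $\bK$. Consequently, if $f$ is a smooth function of finitely many matrix coefficients and $Y\in\gn$, then
\begin{equation}\label{ward}
\int_{\bK_w}\cX_Yf=\int_{\bK_w}\cX_{PY}f .
\end{equation}
\end{Lem}

\begin{proof}
Define $I$ on $\gk$ by $I\gt=0$ and $I(Y-Y^*)=i(Y+Y^*)$ for $Y\in\gn$. This constant operator preserves the tangent spaces. Let $Y_j$ be a local orthonormal frame of $\gm$, and put $X_j=(Y_j-Y_j^*)/\sqrt2$. The $X_j$ and $IX_j$, together with a basis of $\gt$, form an orthonormal frame. The fields from $\gt$ are geodesic.

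For a vector field given by a $\gk$-valued function $X$, we have $\nabla_XX=X(X)$, since the metric is bi-invariant. The Lie bracket of the tangent fields $X$ and $IX$ is $I\,X(X)-(IX)(X)-[X,IX]$, and it is tangent. Applying $I$, we see that $X(X)+(IX)(IX)+I[X,IX]$ is tangent for $X=X_j$. So the mean curvature vanishes provided that
$$\sum_j[X_j,IX_j]=i\sum_j[Y_j,Y_j^*]$$
lies in $\gs$.

Let $U\in\gu$. Up to sign, $(U,\sum_j[Y_j,Y_j^*])$ equals $\sum_j([U,Y_j^*],Y_j)$. This is the trace of $\operatorname{ad}U$ on $\gs/\gb$; note that $U$ normalizes both $\gs$ and $\gb$. The trace vanishes because $U\in\gn$ acts nilpotently. This proves minimality.

The tangential part of a Killing field on a minimal submanifold has zero divergence. The $\epsilon$-neighbourhood of the boundary of $\bK_w$ has volume $O(\epsilon^2)$, so the divergence theorem has no boundary term. This gives \eqref{ward}.
\end{proof}

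\subsection{Passing to the next cell}
If $s_iw<w$, then $\bK_w\cup\bK_{s_iw}$ is $K_i$-invariant, and so $Pe_i=0$ on $\bK_w$. If $s_iw>w$, multiplication is a diffeomorphism $\bK_{s_i}\times_{\TT_K}\bK_w\to\bK_{s_iw}$. By left invariance, its Jacobian is a constant times the squared length of the normal component of $e_i-f_i$. Thus for $f\ge0$,
\begin{equation}\label{rec}
\int_{\bK_{s_iw}}f=C_i\int_{\bK_w}\|Pe_i\|^2\int_{K_i}f(k_ik)\,dk_i\qquad(s_iw>w).
\end{equation}
Put
$$
\sigma_i=\la kv,f_iv\ra,\qquad N_i=|\sigma|^2+|\sigma_i|^2,\qquad r_i=|\sigma|^2/N_i .
$$
The function $N_i$ is left $K_i$-invariant. On each $K_i$-orbit where $N_i\neq0$, the function $r_i$ is uniformly distributed on $[0,1]$.

\begin{Lem}\label{decay}
There is $\epsilon>0$ such that $\int_{\bK_w}|\sigma|^{2s}\le C^{\ell+1}(\ell!)^{-\epsilon}$. In particular, $Z_\beta<\infty$ for all $\beta$.
\end{Lem}

\begin{proof}
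Let first $s=0$. We compare the $L^2$-metric on the Schubert variety $X_w$ with the Fubini--Study metric coming from $L(\rho)$. On $\gn^*$ the latter has eigenvalues proportional to $(\rho,\alpha)$ with respect to the former. The number of roots with $(\rho,\alpha)\le N$ is $O(N)$. By the min-max principle, the ratio of the volume forms on any complex $\ell$-plane is at least $C^{-\ell}\ell!$. The Fubini--Study volume is $C^\ell\deg X_w/\ell!$. Hence
$$\vol\bK_w\le C^{\ell+1}\deg X_w/(\ell!)^2.$$

By Chevalley's formula \cite[\S11.1]{Ku}, $\deg X_w=\sum(\rho,\alpha^\vee)\deg X_{ws_\alpha}$, summed over the elements $ws_\alpha$ covered by $w$. Here $\alpha=\bar\alpha+nc$ is an inversion of $w$, and so are the positive roots $\bar\alpha+jc$ with $j\le n$. So $(\rho,\alpha^\vee)\le C\ell$.

The number of covered elements is bounded. Indeed, $\ell(w)=L(w0)+O(1)$, where $L(y)=\sum|(\bar\alpha,y)|$, summed over the positive roots of $G$. On a line parallel to $\bar\alpha$, the function $L$ is even and convex in $(\bar\alpha,y)$, with slope of absolute value at least $1$. So boundedly many affine reflections in the direction $\bar\alpha$ change the length by $1$. It follows that $\deg X_w\le C^\ell\ell!$ and $\vol\bK_w\le C^{\ell+1}/\ell!$.

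For $s>0$ use $|\sigma|\le1$. For $s<0$ choose $s'\in(-1,s)$. The $K_i$-average of $|\sigma|^{2s'}$ is $N_i^{s'}/(1+s')\le|\sigma|^{2s'}/(1+s')$. Hence \eqref{rec} gives $\int_{\bK_w}|\sigma|^{2s'}\le C^{\ell+1}$. Now interpolate between $s'$ and $0$ by H\"older's inequality.
\end{proof}

\subsection{Normal derivatives}
Let $V,V'\subset L(\rho)$ be finite-dimensional subspaces stable under $\ha+\gn$, and let $M=\pr_V k|_{V'}$. For $Y\in\gu$, put $Y'=\Ad(k^{-1})Y\in\gn$. Then $\|Y'\|=\|Y\|$, and
$$\pr_VYk|_{V'}=M\,Y'|_{V'},\qquad \pr_VY^*k|_{V'}=(Y|_V)^*M.$$
Therefore
\begin{equation}\label{normal}
\|\cX_YM\|+\|\cX_Y\overline M\|\le C_{V,V'}\|Y\|\,\|M\|\qquad(Y\in\gu).
\end{equation}
In particular $|\cX_YN_i|\le C\|Y\|N_i$. Also $\cX_{e_i}N_i=0$. So in \eqref{ward} with $Y=e_i$, we may allow functions that are singular along $\{N_i=0\}$ and homogeneous of degree $s$ in $N_i$. To see this, insert a cutoff $\chi(N_i/\epsilon)$ and use dominated convergence. We do so below without further comment.

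\begin{Lem}\label{ui}
If $-1<s'<0$, then $\int_{\bK_w}N_i^s\,r_i^{s'}\le C\int_{\bK_w}N_i^s$.
\end{Lem}

\begin{proof}
Take $f=N_i^{s-1}(r_i+\epsilon)^{s'}\sigma\bar\sigma_i$. We have $\cX_{e_i}\sigma=\sigma_i$ and $\cX_{e_i}\bar\sigma_i=-\bar\sigma$, while $\cX_{e_i}$ kills $\bar\sigma$ and $\sigma_i$. Thus
$$
\cX_{e_i}f=N_i^s\,\frac{d}{dr_i}\big[r_i(1-r_i)(r_i+\epsilon)^{s'}\big]\ge N_i^s\big[(1+s')(r_i+\epsilon)^{s'}-2\big].
$$
For $Y\in\gu$, the field $\cX_Y$ kills $\sigma$, $\bar\sigma$ and $\sigma_i$, and $|\cX_Y\bar\sigma_i|\le C\|Y\||\sigma|$. Hence $|\cX_{Pe_i}f|\le CN_i^s\,r_i(r_i+\epsilon)^{s'}\le CN_i^s$. Apply \eqref{ward} and let $\epsilon\to0$.
\end{proof}

The last lemma of this section will control the radius of convergence of $n_-$. For $\tau>0$, note that $a_{\tau\rho}=e^{-\tau D/2}$ on $L(\rho)$. Put
$$R_\tau=\|a_{\tau\rho}kv\|^2/|\sigma|^2=\|a_{\tau\rho}n_-v\|^2,$$
and let $\cE_\tau$ be the energy of $a_{\tau\rho}k$. Fix $p_1$ with $\max(s,0)<p_1<1+s$.

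\begin{Lem}\label{energy}
For each $\tau>0$ there is a constant $B$ with the following property. If $\omega\ge0$ is bounded, smooth and non-decreasing, and $R\omega'(R)\le p_1\omega(R)$, then
$$
\int_{\bK_w}\cE_\tau\,\omega(R_\tau)|\sigma|^{2s}\le B\int_{\bK_w}\omega(R_\tau)|\sigma|^{2s}.
$$
\end{Lem}

\begin{proof}
Put $\xi=kv$, $U=\log\|a_{\tau\rho}\xi\|^2$ and $V=\log|\sigma|^2$. Let
$$b=b(U,V)=\chi(V)\,e^{sV}\omega(e^{U-V}),$$
where $\chi$ is a non-decreasing cutoff vanishing near $-\infty$. Then $b_U\ge0$ and $b_V\ge(s-p_1)b$.

Apply \eqref{ward} with $Y=e_\alpha$ and $f=b\,\p_{f_\alpha}U$, all derivatives acting on $\xi$. Since $Pe_\alpha$ kills $\xi$, we obtain
$$
\int\p_{e_\alpha}(b\,\p_{f_\alpha}U)=\int\bp_{((1-P)e_\alpha)^*}(b\,\p_{f_\alpha}U).
$$
Consider the Hermitian form $(Y,Y')\mapsto\bp_{Y'^*}(b\,\p_{Y^*}U)$ on $\gn$. It is positive semidefinite, because $U$ is plurisubharmonic, $b,b_U\ge0$, and $\gn^*$ kills $\sigma$. So its trace on $\gm$ is at most its trace on $\gn$. Summing over $\alpha$ gives
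$$
\int\sum_\alpha\p_{e_\alpha}(b\,\p_{f_\alpha}U)\le\int\sum_\alpha\bp_{f_\alpha}(b\,\p_{f_\alpha}U).
$$
Let $J$ and $Q$ be evaluated at $a_{\tau\rho}k$. By \eqref{kostant}, the integrand on the left is
$$\sum_\alpha\big(b\,Q(e_\alpha)+b_U|J(e_\alpha)|^2\big)+b_V\cE_\tau.$$
The integrand on the right is
$$\sum_\alpha e^{-\tau(\rho,\alpha)}\big(b\,Q(f_\alpha)+b_U|J(e_\alpha)|^2\big).$$
The terms with $b_U$ are larger on the left, so they can be dropped. Now \eqref{linear} and \eqref{Qbound} give
$$
(1+s-p_1)\int b\,\cE_\tau\le C_\tau\int b\,(1+\sqrt{\cE_\tau}).
$$
Absorb the square root into the left side and let $\chi\uparrow1$.
\end{proof}

\section{Proof of Theorem \ref{haar}}\label{S:haar}

The measures $m_\beta$ are invariant under $k\mapsto k^{-1}=k^*$. So each statement about left translations or $n_-$ has a counterpart for right translations or $n_+$.

\subsection{Asymptotic invariance}\label{asinv}
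Let $V,V'$ run over the Demazure submodules of $L(\rho)$. These are the spaces obtained from $\CC v$ by repeatedly passing to the $K_i$-span, and they exhaust $L(\rho)$. The blocks $M=\pr_Vk|_{V'}$ map $\{\sigma\ne0\}$ to the compact metrizable space
$$\Omega=\prod_{V,V'}\mathbb P(\Hom(V',V)).$$
Let $m^i_\beta$ be the probability measure proportional to $N_i^s\vol^\beta$. Pass to a subsequence along which $m_\beta$, the $m^i_\beta$ and their right-handed versions converge on $\Omega$. Call the limits $m$ and $m^i$.

Summing \eqref{rec} over $w$, we get the key inequality
$$
\int\|Pe_i\|^2\,dm^i_\beta\le C/\beta .
$$
Let $V$ be $K_i$-stable, and let $\psi$ be a smooth function on $\mathbb P(\Hom(V',V))$. Apply \eqref{ward} to $N_i^s\psi$ and use \eqref{normal}. This gives
$$
\Big|\int\cX_{e_i}\psi\,dm^i_\beta\Big|\le C_\psi\int\|Pe_i\|\,dm^i_\beta\le C_\psi\beta^{-1/2}.
$$
The real and imaginary parts of $\cX_{e_i}$ generate the Lie algebra of $K_i$. So $m^i$ is $K_i$-invariant on this factor. In particular $r_i$ is uniformly distributed under $m^i$.

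The measure $m_\beta$ is proportional to $r_i^sm^i_\beta$. The function $r_i^s$ is bounded if $s\ge0$, and uniformly integrable by Lemma \ref{ui} if $s<0$. Therefore
\begin{equation}\label{mmi}
m=(1+s)\,r_i^s\,m^i .
\end{equation}

\subsection{Tightness}
We claim that $m$-almost surely the $(v,v)$-entry of every block is non-zero. This is trivial for $V=V'=\CC v$. Suppose it holds for $(V_0,V')$, and let $V$ be the $K_i$-span of $V_0$. For any non-zero $M\in\Hom(V',V)$, the function $k_i\mapsto\pr_{V_0}k_iM$ on $K_i$ is real analytic and not identically zero. By invariance and \eqref{mmi}, $\pr_{V_0}M\ne0$ almost surely. Where this holds, $\pr_{V_0}M$ represents the $(V_0,V')$-block. This proves the claim for $(V,V')$. We enlarge $V'$ in the same way.

So every matrix entry of $k/\sigma(k)$ is tight along our subsequence. The Taylor coefficients of $n_\pm$ and the numbers $h^{-\alpha_i}$, $0\le i\le r$, are polynomials in these entries. A product of positive powers of the $h^{-\alpha_i}$ equals $1$. Hence the image of $h$ in $\TT$ is tight.

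Let $R_\tau^{(N)}$ be the part of $R_\tau$ coming from the finite-dimensional subspace $\{D\le N\}$. By Markov's inequality,
\begin{equation}\label{trunc}
\cE_\tau\le N\quad\Longrightarrow\quad R_\tau\le2R_\tau^{(2N)} .
\end{equation}
Lemma \ref{energy} with $\omega=1$ gives $\int\cE_\tau\,dm_\beta\le B$. Hence $R_\tau$ is tight for every $\tau>0$.

Now consider a set of $n=n_-$ on which every $R_\tau$ is bounded. Put $\mathsf J=\Ad(n)\bar\rho-\hv zn'n^{-1}=\sum_{j\ge0}\mathsf J_jz^{-j}$. We have $(\mathsf J,e_\alpha)=\la nv,f_\alpha v\ra$. So $\|\mathsf J_j\|\le C_\epsilon e^{\epsilon j}$ for every $\epsilon>0$. In a faithful representation, the equation $\hv zn'=n\bar\rho-\mathsf Jn$ gives
$$\|n_j\|\le\frac Cj\sum_{i\ge1}\|\mathsf J_i\|\,\|n_{j-i}\|$$
for large $j$, and each individual coefficient is bounded. By induction $\|n_j\|\le C'_\epsilon e^{2\epsilon j}$. So our set is relatively compact in $\cN^-$.

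Thus the $m_\beta$ are tight on $\cY/\CC^*$. After passing to a further subsequence, they converge to a probability measure there, which we again call $m$.

\subsection{Invariance}
The matrix $k/\sigma(k)$ determines a point of $\cY/\CC^*$ up to the centre of $G$, and $m$ is invariant under this centre. If $k_i\in K_i$ and $\sigma(k_ik)\ne0$, then $k_ik\in\cY$, by Gauss decomposition in $SL_2$. By \eqref{mmi},
$$\int f\,dk=(1+s)\int fN_i^{-s}\,dm^i.$$
So $dk$ is invariant under each $K_i$, on both sides.

We may view $dk$ as a measure on $E$ that is homogeneous under $\CC^*$. It is carried by the open sets $\{C^{-1}<|\sigma|<C\}$, which have finite measure. Let $\gamma\in\cK$, and choose polynomial loops $\gamma_n\to\gamma$ as in Section \ref{analytic}(iii). Then $\gamma_nk\to\gamma k$ for all $k\in E$. By Fatou's lemma, taking the preimage under $\gamma$ does not increase the measure of an open set. The same holds for $\gamma^{-1}$, so $\gamma$ preserves the measure. Theorem \ref{haar} is proved.\qed

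\medskip
In particular, $\gamma k\gamma'\in\cY$ almost surely for fixed $\gamma,\gamma'\in\cK$. By Lemma \ref{cartan} and \eqref{prod}, it follows that $gkg'\in\cG_{t+t'}$ almost surely. We shall also need some moments of $m$.

\begin{Lem}\label{moments}
The function $|h^u|^2$ is $m$-integrable for all small $u\in\ga$. For each $\tau>0$ there is $p>\max(s,0)$ such that $\int R_\tau^p\,dm<\infty$.
\end{Lem}

\begin{proof}
For $\gamma=(\gamma_1,\gamma_2)\in\bK\times\bK$ put $\varrho_\gamma=|\sigma(\gamma_1k\gamma_2^{-1})/\sigma(k)|^2$. Call $\gamma$ \emph{good} if $\varrho_\gamma^p$ is $m$-integrable for all $p$ in a neighbourhood of $\{0,s\}$. Elements of $K_i\times1$ and $1\times K_i$ are good: averaging over $K_i$ gives integrability for $-1<p<1+s$. Invariance of $dk$ gives
$$
\int\varrho_{\gamma^{-1}}^p\,dm=\int\varrho_\gamma^{s-p}\,dm,\qquad
\int\varrho_{\gamma\gamma'}^p\,dm=\int\varrho_\gamma^p\,\varrho_{\gamma'^{-1}}^{s-p}\,dm .
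$$
By H\"older's inequality the good elements form a group. So every $\gamma$ is good.

The $\bK$-orbit of the highest line spans $L(\rho)$. Hence each entry of $k/\sigma$ has a finite moment of some order $2p>2\max(s,0)$. This gives small positive moments of the $|h^{-\alpha_i}|$, and the first assertion follows.

It also gives $\int(R_\tau^{(4B)})^p\,dm<\infty$ for some $p\in(\max(s,0),p_1)$, where $B$ is the constant of Lemma \ref{energy}. Take $\omega(R)=(R/(1+R/T))^p$. By that lemma, the set $\{\cE_\tau\le2B\}$ carries at least half the mass of $\omega(R_\tau)m_\beta$. So by \eqref{trunc},
$$
\int\omega(R_\tau)\,dm_\beta\le2\int\omega(2R_\tau^{(4B)})\,dm_\beta .
$$
Let $\beta\to\infty$ along the subsequence, and then let $T\to\infty$.
\end{proof}

\section{Spherical functions}\label{S:sph}

By invariance of $dk$, the function $\Phi_u$ is bi-invariant. So it is enough to consider $g=a_x$ with $x$ dominant and $t=(c,x)>0$.

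\subsection{Periodicity}\label{periodic}
Write $H(a_xk)=t[y']+\theta c$, and define a positive measure $\nu_x$ on $\ga$ by
$$\int f\,d\nu_x=\int f(y')\,e^{\kappa\theta-(\rho,H(a_xk))}\,dk.$$
Then
\begin{equation}\label{gauss}
\Phi_u(a_x)=\int_\ga e^{-\kappa t(u-y',u-y')/2}\,d\nu_x(y').
\end{equation}

We claim that $\nu_x$ is $\hW$-invariant. Replace $k$ by $kk_i$ and average over $k_i\in K_i$. By \eqref{iwasawa}, the computation takes place in a Levi subgroup of semisimple rank one. We have $H(a_xkk_i)=H_0+\theta'\alpha_i^\vee$, where $H_0$ is orthogonal to $\alpha_i$ and independent of $k_i$. Here $e^{\theta'}$ is the value at a random unit vector of a positive Hermitian form of determinant $1$ on $\CC^2$. So $e^{\theta'}$ is uniformly distributed on an interval $[e^{-b},e^b]$. After multiplication by $e^{-(\rho,H)}$, the law of $\theta'$ becomes even. This proves the claim.

Consequently, if $\Phi_{u_0}(a_x)<\infty$, then $\nu_x$ is locally finite and periodic. In that case $\Phi_u(a_x)$ converges for all $u\in\ga_\CC$ and is entire in $u$.

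The claim used only right invariance, and it holds at any level. Suppose $\kappa\le0$ and $\mu+\rho=\lambda+\kappa d$ with $\lambda\in\ga$. Then
$$\int e^{(\mu,H)}dk=\int e^{t(\lambda,y')-\kappa t|y'|^2/2}\,d\nu_x=\infty,$$
since $\nu_x$ is periodic and non-zero. This proves Remark 1).

\subsection{The radial equation}
Fix $t_0>0$. Let $t\ge t_0$, $\mu=\kappa[u]-\rho$ and $F=e^{(\mu,H)}$, with $u$ real. Put
$$R_i(x)=e^{-(\Lambda_i,x)}\|a_xn_-v_i\|^2\ge1.$$
Then
\begin{equation}\label{Fform}
F(a_xk)\,|\sigma|^{-2s}=e^{(\mu,x)}\,|h^{\kappa(u-u_0)}|^2\prod_iR_i(x)^{(\mu,\alpha_i^\vee)} .
\end{equation}
Let $\tau$ be as in \eqref{depth}. Then $\prod_iR_i(x)\le CR_\tau$. By Jensen's inequality, the energy of $a_xk$ satisfies $e^{\tau\cE}\le CR_\tau$.

For $u$ near $u_0$, the exponents $(\mu,\alpha_i^\vee)$ are near $s$. So by Lemma \ref{moments} and H\"older's inequality,
\begin{equation}\label{dom}
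e^{-(\mu,x)}(1+\cE)\,F(a_xk)\,|\sigma|^{-2s}\ \le\ \text{an $m$-integrable function independent of $x$}.
\end{equation}
Fix such a $u$, and put $\Phi(x)=\Phi_u(a_x)$. It is finite and continuous. By Section \ref{casimir}, the bound \eqref{dom} justifies all differentiations and summations under the integral below.

Let $x$ be regular. Write $e=e_\alpha$, $f=f_\alpha$ and $\widetilde F(k)=F(a_xk)$. Left invariance of $dk$ gives
$$\int\cX_e\bp_e\widetilde F\,dk=\int\cX_f\bp_f\widetilde F\,dk=0.$$
Subtracting, we get
$$
\int(\bp_e\p_e-\bp_f\p_f)\widetilde F\,dk=\int[\bp_f,\bp_e]\widetilde F\,dk=\p_\alpha\Phi .
$$
On the other hand, $\bp_e\p_e\widetilde F=e^{(\alpha,x)}\bp_e\p_eF$ and $\bp_f\p_f\widetilde F=e^{-(\alpha,x)}\bp_f\p_fF$. Together with \eqref{comm} this yields
$$\int\bp_e\p_eF\,dk=\frac{\p_\alpha\Phi}{e^{(\alpha,x)}-1}.$$
Now integrate \eqref{cas}. Since $(\mu,\mu+2\rho)=0$, we obtain
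$$
\Big(\square+2\p_\rho+2\sum_\alpha\frac{\p_\alpha}{e^{(\alpha,x)}-1}\Big)\Phi=0 .
$$
Let $A(x)=e^{(\rho,x)}\prod_\alpha(1-e^{-(\alpha,x)})$. The denominator identity \cite[Ch.~10]{Kac} says that $A(t[y])=\vartheta_{\hv t}(u_0,y)$, and it implies $\square A=0$. So our equation becomes
\begin{equation}\label{wave}
\square(A\Phi)=0 .
\end{equation}
The product formula also shows that $A(t[y])$ vanishes simply on the walls of $\cA$ and nowhere else on $\cA$. Hence $\Theta_{\hv t}(u_0,\cdot)$ is a positive real analytic class function on $K$.

\begin{Prop}\label{HC}
For all $u\in\ga_\CC$, $y\in\cA$ and $t>0$,
$$\Phi_u(a_{y,t})=\Theta_{\kappa t}(u,y)/\Theta_{\hv t}(u_0,y).$$
\end{Prop}

\begin{proof}
Keep $u$ as above. Put $S=1/\kappa t$ and $\Psi(y,S)=S^{-r/2}(A\Phi)(t[y])$. The function $A\Phi$ satisfies $\p_c(A\Phi)=\kappa A\Phi$. A direct substitution then turns \eqref{wave} into the heat equation $\p_S\Psi=\frac12\Delta_y\Psi$ inside $\cA$, for $S<1/\kappa t_0$. The function $\Psi$ is continuous on $\cA$ and vanishes on its boundary. We can write
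$$
\Psi=S^{-r/2}e^{-|y-u|^2/2S}\,\Gamma(y,S),\qquad\Gamma=Ae^{-(\rho,x)}\cdot\Phi e^{-(\mu,x)} .
$$
By \eqref{dom}, $\Gamma$ is bounded. As $S\to0$, each $R_i(x)$ tends to $1$, locally uniformly for $y$ in the open alcove. So by \eqref{Fform}, $\Gamma$ tends locally uniformly to
$$
\mathbf c(u)=\int|h^{\kappa(u-u_0)}|^2\,dm .
$$
Thus $\Psi(\cdot,S)\to(2\pi)^{r/2}\mathbf c(u)\,\delta_u$. The Dirichlet heat kernel of $\cA$ is $(2\pi S)^{-r/2}\vartheta_{1/S}$. By the maximum principle,
\begin{equation}\label{almost}
\Phi_u(a_{y,t})=\mathbf c(u)\,\vartheta_{\kappa t}(u,y)\big/\vartheta_{\hv t}(u_0,y)
\end{equation}
for interior $y$ and $t>t_0$.

Both sides are analytic in $u$ on a neighbourhood of $u_0$ that does not depend on $t_0$. Hence \eqref{almost} holds on that neighbourhood for all $t>0$.

It remains to find $\mathbf c$. Let $t\to0$. The periodization of $e^{-\kappa t|u-y'|^2/2}$ over $Q^\vee$ is then asymptotically constant, uniformly in $u-y'$. So $\Phi_u/\Phi_{u_0}\to1$ by \eqref{gauss}. On the other hand, $\vartheta_{\kappa t}(u,y)/\vartheta_{\kappa t}(u_0,y)\to\Pi(u)/\Pi(u_0)$ by \eqref{poisson}. Since $\mathbf c(u_0)=1$, we get
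$$\mathbf c(u)=\Pi(u_0)/\Pi(u).$$
Now \eqref{almost} and \eqref{poisson} give the formula for $u$ near $u_0$. It extends to the walls of $\cA$ by continuity, and to all $u$ by analyticity.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:proof}

Part (2) is Proposition \ref{HC}. The rest follows from two lemmas.

\begin{Lem}\label{product}
We have $\int\Phi_u(aka')\,dk=\Phi_u(a)\Phi_u(a')$ for $a=a_{y_1,t_1}$, $a'=a_{y_2,t_2}$ and all $u$.
\end{Lem}

\begin{Lem}\label{pw}
The map $\cS$ is a linear bijection from $\cH_{l,t}$ onto $\cT_t$.
\end{Lem}

\subsection{Proof of Lemma \ref{product}}
Let $u$ be real and $F=e^{(\kappa[u]-\rho,H)}$. For $k'\in\cY$, write $a'k'=\gamma\,a_{H(a'k')}n$ as in \eqref{iwasawa}. Then $F(aka'k')=F(ak\gamma)F(a'k')$. The loop $\gamma$ is analytic, so right invariance of $dk$ applies to it. By Tonelli's theorem,
$$
\int\Phi_u(aka')\,dk=\int F(a'k')\Big(\int F(ak\gamma)\,dk\Big)dk'=\Phi_u(a')\Phi_u(a).
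$$
In particular the double integral is finite. For complex $u$ the same computation applies, by Fubini's theorem.\qed

\subsection{Proof of Lemma \ref{pw}}
By Proposition \ref{HC},
$$
\cS(\phi)=\sum_\lambda b_{\kappa t}(\lambda)\,\phi_\lambda\,\chi_\lambda,\qquad
\phi_\lambda=\big\la\phi,\ \overline{\chi_\lambda}/\Theta_{\hv t}(u_0,\cdot)\big\ra .
$$
The function $\Theta_{\hv t}(u_0,\cdot)$ is smooth and positive. So $\phi\mapsto(\phi_\lambda)$ is a bijection of $\cH_{l,t}$ onto the sequences of polynomial growth. For such a sequence, summing the Gaussian series shows that $\cS(\phi)\in\cT_t$.

Conversely, let $F\in\cT_t$. Then $F=\sum F_\lambda\chi_\lambda$, and up to a unimodular constant $F_\lambda$ is the Fourier coefficient of $\Pi F$ at $\lambda+\bar\rho$. Shift the contour to $u'=-2\pi(\lambda+\bar\rho)/\kappa t$. This gives $|F_\lambda|\le C(1+|\lambda|)^Nb_{\kappa t}(\lambda)$, as required.\qed

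\subsection{End of the proof}
We first check that the series $j$ converges. If $N^\lambda_{\lambda_1\lambda_2}\ne0$, then $|\lambda+\bar\rho|\le|\lambda_1+\lambda_2+\bar\rho|$. By convexity,
\begin{align*}
\frac{|\lambda_1+\bar\rho|^2}{t_1}+\frac{|\lambda_2+\bar\rho|^2}{t_2}-\frac{|\lambda+\bar\rho|^2}{t}
&\ge\frac{|\lambda_1+\lambda_2+2\bar\rho|^2-|\lambda_1+\lambda_2+\bar\rho|^2}{t}\\
&\ge\frac{2(\lambda_1+\lambda_2,\bar\rho)}t .
\end{align*}
So the coefficients of $j$ decay exponentially, and $j$ is real analytic on $K^3$. Orthogonality of characters gives
$$
\int_\cA\Theta_{\kappa t}(u,y)\,j(y_1,y_2,y)\,dy=\Theta_{\kappa t_1}(u,y_1)\,\Theta_{\kappa t_2}(u,y_2).
$$
Hence the right side of (1), regarded as an element of $\cH_{l,t}$, has Satake transform $\Phi_u(a)\Phi_u(a')$.

The left side of (1) is a positive functional of $f$. It is finite on the strictly positive function $\Phi_{u_0}$, by Lemma \ref{product}, so it is given by a finite measure on $\cA$. By the same lemma its Satake transform is also $\Phi_u(a)\Phi_u(a')$. Now Lemma \ref{pw} proves (1).

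By Lemma \ref{product}, $\cS(\phi*\phi')=\cS(\phi)\cS(\phi')$. Together with Lemma \ref{pw} this proves (3), including associativity and commutativity.

Finally, let $l\le0$. Since $\cA$ is compact, $|f(g)|\le C\|g\|^{2s}$ on $\cG_t$, where the norm is taken in $L(\rho)$. Also
$$\|aka'\|\ge|\la aka'v,v\ra|=C'|\sigma(k)|$$
with $C'>0$. So $f(aka')|\sigma(k)|^{-2s}$ is a bounded function on $\cY/\CC^*$. It is continuous by \eqref{prod} and Lemma \ref{cartan}. Therefore the expression in (4) converges to $\int f(aka')\,dk$ along every subsequence provided by Theorem \ref{haar}. By (1), this value does not depend on the subsequence. This proves (4).\qed

\end{document}
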